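# Free entropy beyond convexity: three problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that free Fisher information can jump along the semicircular flow, which answers Voiculescu's continuity problem in the negative. We show that non-microstates free entropy violates the change-of-variables formula even for diagonal linear maps. Finally, for every $c\in(0,\infty)$ we construct a group factor whose 1-bounded entropy is exactly $c$. No algebra with finite nonzero 1-bounded entropy was previously known.

## 1. Introduction

Let $X=(X_1,\dots,X_m)$ be bounded self-adjoint elements of a tracial von Neumann algebra, and let $S$ be a standard free semicircular family free from $X$. Voiculescu [V94, V98] defined the microstates free entropy $\chi$, the free Fisher information $\Phi^*$, and the non-microstates free entropy
$$\chi^*(X)=\frac m2\log 2\pi e+\frac12\int_0^\infty\Big(\frac m{1+t}-\Phi^*(X+\sqrt t\,S)\Big)dt .$$

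Biane, Capitaine and Guionnet [BCG] proved $\chi\le\chi^*$. For Gibbs laws of sufficiently regular convex potentials, Dabrowski [D] proved that $\chi=\chi^*$, that the limsup and liminf versions of $\chi$ agree, and that $t\mapsto\Phi^*(X+\sqrt tS)$ is Hölder continuous; see also [J20]. In 2026 OpenAI found a tuple with $-\infty<\chi<\chi^*$; see [J26]. We settle three further questions, which to our knowledge were open.

**Continuity.** Voiculescu proved that $t\mapsto\Phi^*(X+\sqrt tS)$ is finite, decreasing and right-continuous on $(0,\infty)$ [V98], and asked whether it is continuous [V02]. Dabrowski's theorem answers yes in the convex case. In general the answer is no.

**Theorem 1.** *Let $\Gamma$ be an infinite ICC group with property (T), for example $SL_3(\mathbb Z)$. There is a finite self-adjoint tuple $X$ in $L(\Gamma)$ such that $t\mapsto\Phi^*(X+\sqrt tS)$ is discontinuous at some $t_0\in(0,\infty)$.*

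In particular, the integral formula for $\Phi^*$ in [D, Theorem A] fails in general.

**Change of variables.** Microstates entropy has a change-of-variables formula, whose linear case is $\chi(AX)=\chi(X)+\log|\det A|$ [V94]. For $\chi^*$ this is known when $A$ is a multiple of an orthogonal matrix [V98]. The lack of a general formula is singled out in [D] as an obstacle to computing $\chi^*$. The formula is false already in the linear case.

**Theorem 2.** *For every $R>0$ there are a Connes-embeddable tuple $Z$ and a positive diagonal matrix $A$ such that $\chi^*(Z)$ and $\chi^*(AZ)$ are finite and*
$$|\chi^*(AZ)-\chi^*(Z)-\log\det A|>R .$$

**A real-valued invariant.** A basic aim of free entropy is to obtain numerical invariants of II$_1$ factors by counting matrix approximations. The invariant that emerged is the 1-bounded entropy $h(M)$ of Jung [Ju07] and Hayes [H]. Its known values were $-\infty$, $0$ and $+\infty$. It is finite for property (T) factors [HJK], and for finitely presented sofic groups with vanishing first $\ell^2$-Betti number [Sh]. Hayes, Jekel and Kunnawalkam Elayavalli [HJK, §1.1] point out that it is not known whether any algebra has $0<h(M)<\infty$.

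**Theorem 3.** *For every $c\in(0,\infty)$ there is an ICC group $G_c$, an increasing union of finitely generated virtually free groups, such that*
$$h(L(G_c))=c .$$
*The value is the same if the limsup over matrix sizes in the definition of $h$ is replaced by a liminf.*

So free entropy distinguishes a continuum of group factors. Each of them has trivial fundamental group, because $h(M^t)=t^{-2}h(M)$ [HJK]. This contrasts with the free group factors, which were recently shown to have full fundamental group (see the account in [AG]).

We do not decide whether the limsup and liminf versions of $\chi$ agree for every tuple.

**Credit for methods.** The cumulant inequality (2.4) is essentially the one in OpenAI's example, presented in [J26]. It is a free analogue of a bound of Schramm and Wein [SW]. The new step for Theorem 1 is the all-or-nothing estimate in Lemma 2.3. Section 3 uses the iterated covering technique of [Ju16, HJK], which was developed for upper bounds; here it also gives the matching lower bound. As we recall it, long words with free prefixes also appear in OpenAI's solution of the free group factor problem.

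Sections 2 and 3 are independent and use separate notation.

## 2. Proofs of Theorems 1 and 2

### 2.1. Setup

Let $Q=L(\Gamma)$, with canonical unitaries $u_g$. Call $g_1,\dots,g_n\in\Gamma$ (repetitions allowed) a *$\rho$-list* if
$$\Big\|\frac1n\sum_i\pi(g_i)-\Pi\Big\|\le\rho$$
for every unitary representation $\pi$, where $\Pi$ is the projection onto the invariant vectors. By property (T), $\rho$-lists exist for every $\rho>0$: take all words of a fixed large length in a symmetric generating list, half of whose entries are the identity.

Write $u_i=u_{g_i}$. For a $\rho$-list, the regular representation gives $\|\sum u_i\|\le\rho n$. In particular, at most $\rho n$ of the $g_i$ are the identity.

Given any list and weights $s_i>0$, let $c_1,\dots,c_n$ be free circular elements with $\|c_i\|_2=1$, and put
$$M=Q*W^*(c_1,\dots,c_n),\qquad Y_i=\sqrt{s_i}\,u_i+c_i,\qquad \mathcal Y=W^*(Y_1,\dots,Y_n).$$
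Then $M$ is a II$_1$ factor and $Q'\cap M=\mathbb C$. Let $E$ be the conditional expectation onto $\mathcal Y$.

For a tuple $y$, let $\hat y=(\sqrt2\operatorname{Re}y_i,\sqrt2\operatorname{Im}y_i)_i$. Then $\hat c$ is a standard semicircular family, and the conjugate variables of $\hat Y$ are $E(\hat c)$ [V98]. Multiplying a variable by $\lambda$ divides its conjugate variable by $\lambda$. Also $c_i-Ec_i=-\sqrt{s_i}(u_i-Eu_i)$. Hence, for $\lambda_i>0$,
$$\Phi^*\big(\widehat{(\lambda_iY_i)_i}\big)=2\sum_i\lambda_i^{-2}\big(1-s_i\|u_i-Eu_i\|_2^2\big).\tag{2.1}$$

Let $e$ be the Jones projection of $\mathcal Y\subset M$, and let $\mathcal H=L^2(\langle M,e\rangle,\operatorname{Tr})$. Recall that $e$ commutes with $\mathcal Y$, that $e\langle M,e\rangle e=\mathcal Ye$, and that $\|xe\|_{\mathcal H}=\|x\|_2$ for $x\in M$. The group $\Gamma$ acts on $\mathcal H$ by conjugation, and
$$\langle u_geu_g^*,e\rangle=\|Eu_g\|_2^2.$$

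Put $\zeta=\Pi e$. It lies in the closed convex hull of the projections $u_geu_g^*$, so $\zeta\in Q'\cap\langle M,e\rangle$ and $0\le\zeta\le1$. Decomposing $e=\zeta+(e-\zeta)$ gives, for every $\rho$-list $h_1,\dots,h_l$ and every $g\in\Gamma$,
$$\Big|\frac1l\sum_i\|Eu_{h_i}\|_2^2-\|\zeta\|_{\mathcal H}^2\Big|\le\rho,\qquad \|Eu_g\|_2^2\ge2\|\zeta\|_{\mathcal H}^2-1.\tag{2.2}$$

### 2.2. A weak signal cannot be estimated

**Lemma 2.1.** *If $A=\sum_is_i(u_i+u_i^*)$ has norm at most $10^{-4}$, then $\|Eu_g\|_2^2\le0.03$ for all $g\ne1$.*

*Proof.* Write $\hat Y=X+S$ with $S=\hat c$. For a multi-index $I=(i_1,\dots,i_k)$, $k\ge0$, define a linear functional on noncommutative polynomials by its values on monomials:
$$D_I(p)=\sum_{p=p_0x_{i_1}p_1\cdots x_{i_k}p_k}\tau(p_0(\hat Y))\cdots\tau(p_k(\hat Y)).$$
Sort the moment-cumulant formula by the block containing the first entry. For any $x\in M$ this gives
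$$\tau(x\,p(\hat Y))=\sum_I\kappa(x,\hat Y_{i_1},\dots,\hat Y_{i_k})\,D_I(p).\tag{2.3}$$
By freeness, the cumulant equals $\kappa(x,X_I)$ if $x\in Q$, and $\kappa(x,S_I)$ if $x\in W^*(S)$.

Let $W_I\in W^*(S)$ be the Wick products, which are orthonormal. When $X=0$, the Fock space expansion of a monomial says that $\tau(W_I^*p(S))=D_I(p)$. The functionals $D_I$ are unitriangular with respect to degree, so (2.3) gives $\kappa(W_I^*,S_J)=\delta_{IJ}$.

Applying (2.3) again for general $X$ yields $\tau(W_I^*p(\hat Y))=D_I(p)$. Bessel's inequality gives $\sum_I|D_I(p)|^2\le\|p(\hat Y)\|_2^2$. By (2.3) and Cauchy–Schwarz,
$$\|Ex\|_2^2\le\sum_I|\kappa(x,X_I)|^2\qquad(x\in Q).\tag{2.4}$$

The right side is unchanged if $X$ is replaced by $(\sqrt{s_i}u_i,\sqrt{s_i}u_i^*)_i$, since this is a unitary change of coordinates. By Möbius inversion, a cumulant of $k+1$ group unitaries has modulus at most $16^k$. It vanishes unless their ordered product is the identity: if every block of a noncrossing partition has trivial product, then so does the whole word, as one sees by removing interval blocks successively. Thus for $g\ne1$,
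$$\|Eu_g\|_2^2\le\sum_{k\ge1}256^k\,\tau(u_gA^k)\le\sum_{k\ge1}0.0256^k<0.03.\qquad\blacksquare$$

### 2.3. Estimation is all or nothing

**Lemma 2.2.** *Let $\mathcal K$ be an $M$-$Q$ bimodule of finite left $M$-dimension. Then $\|\sum_ic_i\xi u_i^*\|\le2\sqrt n\,\|\xi\|$ for all $\xi\in\mathcal K$.*

*Proof.* We can write $\mathcal K=M_{1,k}(L^2M)p$, where $Q$ acts on the right through a normal unital homomorphism $\psi:Q\to pM_k(M)p$.

Suppose first that $\psi$ takes values in $M_k(Q)$. In the Fock model
$$L^2M=\bigoplus_{l\ge0}L^2Q\otimes(\mathbb C^{2n}\otimes L^2Q)^{\otimes l}$$
we have $c_i=\ell_i+\ell_{n+i}^*$. The $\ell_j$ are isometries with orthogonal ranges, and they commute with the right action of $Q$. Let $R_i$ be right multiplication by $\psi(u_i)^*$. Then $\sum\ell_iR_i$ and $\sum\ell_{n+i}^*R_i$ both have norm at most $\sqrt n$, which proves the bound in this case.

For general $\psi$ we use the theorem of Ioana, Peterson and Popa [IPP, Theorem 4.3]: a property (T) subfactor of a corner of a tracial amalgamated free product intertwines, in Popa's sense [P], into one of the two sides. Here
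$$M_k(M)=M_k(Q)*_{M_k(\mathbb C)}M_k(L(\mathbb F_{2n})).$$
Let $r$ be a nonzero projection in $\psi(Q)'\cap pM_k(M)p$. The factor $\psi(Q)r$ cannot intertwine into the second side, because a property (T) II$_1$ factor does not embed in an amplification of a free group factor [CJ].

So there are a normal homomorphism $\theta:Q\to M_l(Q)$, possibly non-unital, and a nonzero partial isometry $v\in M_{k,l}(M)$ with $vv^*\le r$ and $\psi(x)v=v\theta(x)$. The map $\xi\mapsto\xi v$ embeds the sub-bimodule $\mathcal Kvv^*$ in a bimodule of the kind already treated. By maximality, $\mathcal K$ is a direct sum of such sub-bimodules. $\blacksquare$

**Lemma 2.3.** *Take a $\rho$-list with all weights $s_i=1/t$, and put $\delta=\rho+2\sqrt{t/n}$. Then $q_0=\|\zeta\|^2_{\mathcal H}$ satisfies*
$$q_0(1-q_0)\le6\delta+1296\,\delta^2.$$

*Proof.* For $\varepsilon>0$ let $f=1_{[\varepsilon,1]}(\zeta)$. This projection commutes with $Q$ and has finite trace, so $\mathcal Hf$ is an $M$-$Q$ bimodule.

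Its left dimension is $\operatorname{Tr}f$. Indeed, $e$ has central support $1$, so $f=\sum_j v_j^*v_j$ for partial isometries with $v_jv_j^*=p_je$ and $p_j\in\mathcal Y$. As a left module, $\mathcal Hf\cong\bigoplus_j L^2(M)p_j$.

On $\mathcal Hf$ consider the operator
$$T\xi=\frac1n\sum_i(u_i+\sqrt t\,c_i)\,\xi\,u_i^* .$$
By Lemma 2.2, $\|T-\Pi\|\le\delta$. Since $u_i+\sqrt tc_i\in\mathcal Y$, the operator $T$ commutes with left multiplication by $e$. So the commutator of $\Pi$ with left multiplication by $e$ has norm at most $2\delta$.

Apply this to the invariant vector $\zeta f$, using $\Pi(e\zeta f)=\zeta^2f$, and let $\varepsilon\to0$. We get
$$\|e\zeta-\zeta^2\|_{\mathcal H}\le2\delta.$$

Write $\approx_k$ for distance at most $k\delta$ in $\mathcal H$. Taking adjoints gives $e\zeta\approx_2\zeta^2\approx_2\zeta e$. Define $a\in\mathcal Y$ by $e\zeta e=ae$, so that $0\le a\le1$ and $\tau(a)=q_0$. Then
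$$ae\approx_4e\zeta\approx_2\zeta^2,\qquad a^2e=e\zeta e\zeta e\approx_4e\zeta^2e\approx_2ae .$$
In particular $\|a-a^2\|_2\le6\delta$.

For $u=u_g$ we have $uae\approx_6u\zeta^2=\zeta^2u\approx_6aeu$. Multiplying on the left by $1-a$ gives $\|(1-a)ua\|_2\le18\delta$. The same bound holds for $u^*$, so $\|ua-au\|_2\le36\delta$ for every $g$. Since $Q'\cap M=\mathbb C$, averaging over $\Gamma$ gives $\|a-q_0\|_2\le36\delta$. Finally,
$$q_0(1-q_0)=\tau(a-a^2)+\|a-q_0\|_2^2.\qquad\blacksquare$$

### 2.4. Proof of Theorem 1

Take a $\rho$-list with $\rho=10^{-13}$, and let $X=\hat u$. With weights $s_i=1/t$, put $q(t)=\frac1n\sum_i\|Eu_i\|_2^2$. By (2.1),
$$\Phi^*(X+\sqrt tS)=\frac{2n}t-\frac{2n}{t^2}\,(1-q(t)).$$

Let $t_1=10^{-8}n$. For $0<t\le t_1$ we have $\delta\le10^{-3}$, so Lemma 2.3 gives $q_0\notin[0.01,0.99]$. By (2.2),
$$q(t)\notin[0.02,0.98]\qquad(0<t\le t_1).$$

Since $u_i+\sqrt tc_i\in\mathcal Y$, we have $q(t)\ge1-t$. So $q(t)>0.98$ for small $t$. At $t=t_1$, the operator in Lemma 2.1 has norm at most $2\rho n/t_1<10^{-4}$. Hence $q(t_1)\le\rho+0.03$, which forces $q(t_1)<0.02$. Therefore $q$ is discontinuous on $(0,t_1]$. $\blacksquare$

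### 2.5. Proof of Theorem 2

Take $\Gamma=SL_3(\mathbb Z)$, so that $M$ is Connes-embeddable. Concatenate two lists:

1. a $10^{-2}$-list of length $n_1$, with all weights $100$ and total weight $\sigma_1=100n_1$;
2. for an arbitrary $\sigma_2\ge10\sigma_1$, a $(10^{-5}/\sigma_2)$-list of length $n_2$, with all weights $\sigma_2/n_2$.

Let $A_a$ multiply the first $2n_1$ coordinates of $\hat Y$ by $a>0$ and fix the others. Put $a_1=a$ and $a_2=1$.

The tuple $A_a\hat Y+\sqrt tS$ has the form in (2.1). In block $b$, we have $\lambda_i^2=a_b^2+t$, and the weights are multiplied by $a_b^2/(a_b^2+t)$. Let $m_b(a,t)\in[0,1]$ be the average of $\|u_i-Eu_i\|_2^2$ over block $b$ for these weights. It is measurable in $t$, being an infimum of continuous functions. Integrating (2.1) gives
$$\chi^*(A_a\hat Y)=(n_1+n_2)\log2\pi e+\log\det A_a+I(a),$$
$$I(a)=\sum_{b=1}^2\sigma_b\int_0^\infty m_b(a,t)\,\frac{a_b^2\,dt}{(a_b^2+t)^2}.$$
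Both integrals are against probability measures, so all these entropies are finite.

Fix $t>0$. For small $a$, the operator in Lemma 2.1 has norm at most $2\sigma_1a^2/t+2\cdot10^{-5}\le10^{-4}$. Thus $m_2(a,t)\ge0.9$.

For large $a$, the weights in block 1 are at least $50$, so $m_1(a,t)\le0.02$. By (2.2), $\|\zeta\|^2_{\mathcal H}\ge0.97$, and hence $\|Eu_g\|_2^2\ge0.94$ for every $g$. Thus $m_2(a,t)\le0.1$.

Fatou's lemma now gives
$$\liminf_{a\to0}I(a)\ge0.9\,\sigma_2,\qquad \limsup_{a\to\infty}I(a)\le\sigma_1+0.1\,\sigma_2\le0.2\,\sigma_2 .$$
Choose $\sigma_2>2R$. Then take $Z=A_a\hat Y$ and $A=A_{a'/a}$, with $a$ small and $a'$ large. $\blacksquare$

## 3. Proof of Theorem 3

The group will contain elements $u_0,u_1,\dots$, each expressed by a long word involving the next. In an $N$-dimensional approximation, $u_j$ has about $2^{-j}N^2$ real parameters. We arrange that knowing $u_{j-1}$ to precision $e^{-c2^{j-1}}$ is equivalent, up to a small entropy cost, to knowing $u_j$ to precision $e^{-c2^j}$. Every level then carries the same entropy $cN^2$.

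### 3.1. The invariant

On $M_N(\mathbb C)$ we use the normalized trace $\operatorname{tr}$ and its norms $\|\cdot\|_1$ and $\|\cdot\|_2$. Let $G$ be a countably infinite group. For finite $E\subset G$ and $\delta>0$, let $\operatorname{Mic}(E,\delta,N)$ be the set of maps $\pi:G\to U(N)$ with
$$\|\pi(\gamma\gamma')-\pi(\gamma)\pi(\gamma')\|_2<\delta,\qquad|\operatorname{tr}\pi(\gamma)-1_{\gamma=1}|<\delta\qquad(\gamma,\gamma'\in E).$$

For finite $F\subset G$, an *orbital $(F,\varepsilon)$-ball* consists of the maps having a unitary conjugate within $\varepsilon$ of a given map, in $\|\cdot\|_2$, at every element of $F$. Let $K_N(F,\varepsilon;E,\delta)$ be the least number of such balls covering $\operatorname{Mic}(E,\delta,N)$. Then
$$h(L(G))=\sup_{F,\varepsilon}\ \inf_{E,\delta}\ \limsup_{N\to\infty}\frac1{N^2}\log K_N(F,\varepsilon;E,\delta).$$

This is Hayes's definition in its orbital form, applied to the real and imaginary parts of the group unitaries. Microstates for these generators can be rounded to unitaries by polar decomposition. The value depends only on the tracial algebra [H, Appendix A].

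### 3.2. The group

Fix $c>0$. For $j\ge1$ put
$$a_j=c2^j,\qquad L_j=\lceil e^{2\sqrt{a_j}}\rceil,\qquad\Lambda_j=\sqrt{L_j},\qquad\ell_j=\Big\lfloor\frac{a_j}{2\log\Lambda_j}\Big\rfloor,\qquad t_j=a_j^{-5}.$$
Choose $j_0\ge2$ so that $\Lambda_j\ge32$ and $t_j\le\frac12$ for $j\ge j_0$. Implied constants below depend only on $c$. For $j\ge j_0$,
$$\log\Lambda_j=O(\sqrt{a_j}),\qquad\ell_j=O(\sqrt{a_j}),\qquad\Lambda_j^{-1}e^{a_{j-1}}\le\Lambda_j^{\ell_j}\le e^{a_{j-1}}.\tag{3.1}$$

Let $B$ be free of rank two, and choose $b_1,b_2,\ldots\in B$ that freely generate a subgroup. Let $D_j=\langle z_1,\dots,z_j\rangle\cong(\mathbb Z/2)^j$, with $D_0$ trivial. Set $P_0=B$ and define HNN extensions
$$P_j=\big\langle P_{j-1}\times\langle z_j\rangle,\ g_j\ \big|\ [g_j,D_{j-1}]=1\big\rangle,\qquad G_j=\big\langle P_j,\ u_j\ \big|\ [u_j,D_j]=1\big\rangle .$$

Thus $G_j$ is generated by $D_j$ and finitely many *letters*, subject only to the following relations. The two generators of $B$ and the letter $u_j$ commute with $D_j$, and each $g_i$ commutes with every $z_k$ for $k\ne i$. So $P_j$ and $G_j$ are finitely generated and virtually free.

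Let $w_L(x)=b_1xb_2x\cdots b_Lx$. Define
$$x_{j,0}=u_j,\qquad x_{j,k+1}=w_{L_j}(x_{j,k}),\qquad v_j=x_{j,\ell_j}.$$
All these elements commute with $D_j$. Map $G_{j-1}$ to $G_j$ by the identity on $P_{j-1}$ and
$$u_{j-1}\longmapsto u_j\,g_j\,v_j.\tag{3.2}$$

This map is injective, because it is the composite of two injective maps. The first is $G_{j-1}\to P_j$ with $u_{j-1}\mapsto g_j$, which is injective by Britton's lemma. The second is the automorphism $\alpha$ of $G_j$ that sends $g_j$ to $u_jg_jv_j$ and fixes the other generators.

Define $G_c=\bigcup_jG_j$.

**The group is ICC.** The group $G_j$ is an HNN extension of $\alpha(P_j)\supset G_{j-1}$, with stable letter $u_j$ centralizing $D_j$. So an element of $G_{j-1}\setminus D_j$ has infinitely many conjugates under powers of $u_j$. An element of $D_j\setminus D_{j-1}$ has infinitely many conjugates under powers of $g_j$. Every nontrivial element is of one of these types.

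**The prefixes are free.** Suppose $x$ has infinite order and $\langle B,x\rangle=B*\langle x\rangle$. Then $w_L(x)$ has the same two properties, because every nonzero power of $b_1^{-1}w_L(x)$ begins and ends with $x^{\pm1}$. Moreover, the prefixes
$$p_i=b_1xb_2\cdots xb_i\qquad(1\le i\le L)$$
are free, being Nielsen equivalent to $b_1,xb_2,\dots,xb_L$. By induction this applies to every $x=x_{j,k}$.

### 3.3. Good representations and covering tools

Fix $J\ge j_0$. Call a unitary representation $\pi:G_J\to U(N)$ *good* if the following hold for $j_0\le j\le J$.

- **(G1)** The commutant $\mathcal A_j$ of $\pi(D_j)$ has dimension at most $(1+1/J)2^{-j}N^2$.
- **(G2)** For $k<\ell_j$, with $p_i$ the prefixes of $w_{L_j}(x_{j,k})$, the operator $\sum_{i\le L_j}\operatorname{Ad}\pi(p_i)$ on $M_N(\mathbb C)$ has at most $2t_jN^2$ singular values outside $[t_j\Lambda_j,3\Lambda_j]$.
- **(G3)** For $s_j=z_jg_jz_jg_j^{-1}$, the operator $1-\operatorname{Ad}\pi(s_j)$ has at most $t_jN^2$ singular values below $t_j$.

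**Lemma 3.1.** *There are a finite set $E_J\subset G_J\setminus\{1\}$ and $\delta_J>0$, independent of $N$, such that every representation with $|\operatorname{tr}\pi|<\delta_J$ on $E_J$ is good.*

*Proof.* The normalized trace of $\operatorname{Ad}\pi(\gamma)$ is $|\operatorname{tr}\pi(\gamma)|^2$. Averaging over $D_j$ gives (G1). The same formula shows that, as the traces of nontrivial elements tend to zero, the singular value distributions in (G2) and (G3) converge to those in the regular representation.

For $L$ free group elements $p_i$, the bipartite graph joining $(\gamma,0)$ to $(p_i\gamma,1)$ is a union of $L$-regular trees. So the symmetrized distribution of $|\sum p_i|$ is Kesten's measure [K], with density
$$\frac{L\sqrt{4(L-1)-x^2}}{2\pi(L^2-x^2)},\qquad|x|\le2\sqrt{L-1}.$$
For $t\le1$ it gives $[-t\sqrt L,t\sqrt L]$ mass at most $4t/\pi<2t$. This proves (G2).

By Britton's lemma, $s_j$ has infinite order. The set $\{z\in\mathbb T:|1-z|\le t\}$ has measure at most $t/2$. This proves (G3). $\blacksquare$

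A *family* is a set $\Omega$ of good $N$-dimensional representations of $G_J$ that all have the same restriction to $P_J$. Write
$$d_\gamma(\Omega)=\sup_{\pi,\pi'\in\Omega}\|\pi(\gamma)-\pi'(\gamma)\|_2.$$
To *split at cost $\kappa$* means to partition into at most $e^{\kappa N^2}$ pieces. Under successive splittings, costs add and diameters do not increase.

We use four covering facts.

**(C1)** A ball of radius $R$ in a complex normed space of dimension $n$ has an $r$-net of size at most $(1+2R/r)^{2n}$. By (G1), a family with $d_{u_j}\le R$ therefore splits into pieces with $d_{u_j}\le r$ at cost $2^{2-j}\log(1+4R/r)$.

**(C2)** The set $\{\Theta\in M_N(\mathbb C):\|\Theta\|_1\le\alpha,\ \|\Theta\|_2\le\beta\}$ splits into pieces of diameter at most $4r$ at cost $4(\alpha/r)^2\log(1+4\beta/r)$.

To see this, cut the singular values of $\Theta$ at $r^2/\alpha$. The lower part has 2-norm at most $r$. The upper part has rank at most $k=\lfloor N(\alpha/r)^2\rfloor$. It is a product of an $N\times k$ matrix of 2-norm at most $\beta$ and a $k\times N$ contraction. By (C1), approximate the first factor within $r/2$ in 2-norm and the second within $r/(2\beta)$ in operator norm.

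**(C3)** Let $s$ be a unitary such that $1-\operatorname{Ad}s$ has at most $tN^2$ singular values below $t$. The unitaries $V$ with $\|Vs-sV\|_2\le2\rho$ split into pieces of diameter at most $6\rho/t$ at cost $2t\log(1+2t/\rho)$.

Indeed, the component of $V$ orthogonal to the exceptional singular subspace has norm at most $2\rho/t$. Approximate the other component within $\rho/t$ by (C1).

**(C4)** There is an absolute constant $C$ such that, for $0<r\le1$, the group $U(n)$ has an operator-norm $r$-net of size at most $(C/r)^{n^2}$, and every 2-norm ball of radius $r$ in $U(n)$ has Haar measure at most $(Cr)^{n^2}$. These follow from Szarek's covering estimates [Sz].

### 3.4. Passing between levels

Fix $j$ with $j_0\le j\le J$, and drop the subscript $j$ from $a,L,\Lambda,\ell,t$. Put
$$\kappa=8t\log(1+8L/t)=O(a^{-9/2}).$$

**Lemma 3.2.** *Let $x=x_{j,k}$ and $y=x_{j,k+1}$ with $k<\ell$. A family with $d_x\le\rho\le t^2/L^2$ splits at cost $\kappa$ into pieces satisfying*
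$$d_y\le4\Lambda\rho,\qquad d_x\le\frac{d_y}{t\Lambda}+\frac\rho4 .$$

*Proof.* Fix $\pi_0$ in the family. For each $\pi$ in the family put
$$\xi=\pi(x)\pi_0(x)^*-1,\qquad\eta=\pi(y)\pi_0(y)^*-1,\qquad\xi_i=\pi_0(p_i)\,\xi\,\pi_0(p_i)^*.$$
Since $\pi$ and $\pi_0$ agree on $B$, we have $1+\eta=(1+\xi_1)\cdots(1+\xi_L)$. Hence $\eta=\mathcal J\xi+\Theta$, where
$$\mathcal J=\sum_i\operatorname{Ad}\pi_0(p_i),\qquad\Theta=\sum_{i<i'}\xi_i(1+\xi_{i+1})\cdots(1+\xi_{i'-1})\,\xi_{i'}.$$
Each $1+\xi_i$ is unitary, so $\|\Theta\|_1\le L^2\rho^2$. Also $\|\Theta\|_2\le\|\eta\|_2+\|\mathcal J\xi\|_2\le2L\rho$.

By (C2) with $r=t\rho$, we can split at cost $4t^2\log(1+8L/t)$ so that $\Theta$ varies by at most $4t\rho$ on each piece.

Let $W$ be the spectral subspace of $|\mathcal J|$ for the complement of $[t\Lambda,3\Lambda]$. By (G2) and (C1), a further splitting at cost $4t\log(1+2L/t)$ makes the $W$-component of $\xi$ vary by at most $2t\rho/L$. The total cost is at most $\kappa$.

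Take two representations in one piece, with differences $\Delta\xi$ and $\Delta\eta$. The norms of these differences are the distances between the two representations at $x$ and at $y$. Let $\xi^\perp$ be the component of $\Delta\xi$ in $W^\perp$. Since $\|\mathcal J\|\le L$,
$$\|\Delta\eta-\mathcal J\xi^\perp\|_2\le6t\rho .$$
It follows that $\|\Delta\eta\|_2\le3\Lambda\rho+6t\rho\le4\Lambda\rho$, and that
$$\|\Delta\xi\|_2\le\frac{\|\Delta\eta\|_2+6t\rho}{t\Lambda}+\frac{2t\rho}L\le\frac{\|\Delta\eta\|_2}{t\Lambda}+\frac\rho4.\qquad\blacksquare$$

**Proposition 3.3.** *There are $\epsilon_j>0$ and $R_j\ge1$, independent of $J$ and $N$, with $\sum_j\epsilon_j<\infty$ and $\log R_j\le a_{j-1}+O(\sqrt{a_j})$, such that the following hold for $j_0\le j\le J$.*

*(a) For $0<\rho\le1$, a family with $d_{u_j}\le\rho/R_j$ splits at cost $\epsilon_j$ into pieces with $d_{u_{j-1}}\le\rho$.*

*(b) A family with $d_{u_{j-1}}\le e^{-a_{j-1}}$ splits at cost $\epsilon_j$ into pieces with $d_{u_j}\le e^{-a_j}$.*

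*Proof.* Put $\rho_0=(4\Lambda)^{-\ell}t^2/L^2$ and $R_j=2/\rho_0$. The bound on $\log R_j$ follows from (3.1).

(a) Apply Lemma 3.2 for $k=0,\dots,\ell-1$. At cost $\ell\kappa$ we get $d_{v_j}\le(4\Lambda)^\ell\rho/R_j\le\rho/2$. By (3.2), $d_{u_{j-1}}\le d_{u_j}+d_{v_j}\le\rho$.

(b) We use four steps.

*Step 1: recover $u_j$ and $v_j$ coarsely.* Both elements commute with $z_j$, so (3.2) gives
$$z_j\,u_{j-1}z_ju_{j-1}^{-1}=u_js_ju_j^{-1}.$$
Fix $\pi_0$ in the family. By this identity, each unitary $\pi_0(u_j)^*\pi(u_j)$ commutes with $\pi_0(s_j)$ up to $2e^{-a/2}$. By (G3) and (C3), we can split at cost $O(ta)$ so that $d_{u_j}\le6e^{-a/2}/t$. Then (3.2) gives $d_{v_j}\le7e^{-a/2}/t$.

*Step 2: localize all the $x_{j,k}$.* Use (C1) to reduce $d_{u_j}$ to $\rho_0$. By (3.1), the ratio of the two radii is at most $e^{O(\sqrt a)}$, so the cost is $O(2^{-j}\sqrt a)$. Now apply Lemma 3.2 as in (a). At cost $\ell\kappa$ we obtain $d_{x_{j,k}}\le t^2/L^2$ for all $k\le\ell$.

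*Step 3: work backwards from $v_j$.* Put
$$r_k=\frac7t\,e^{-a/2}\Big(\frac4{t\Lambda}\Big)^{\ell-k}.$$
By (3.1), $r_k\ge e^{-a}$. By Step 1, $d_{x_{j,\ell}}\le r_\ell$.

Suppose $d_{x_{j,k+1}}\le r_{k+1}$, and let $\rho\le t^2/L^2$ be the current bound on $d_{x_{j,k}}$. If $\rho>r_k$, Lemma 3.2 improves this bound to $r_k/4+\rho/4\le\rho/2$. After at most $2a$ applications we have $d_{x_{j,k}}\le r_k$.

Do this for $k=\ell-1,\dots,0$. The total cost is at most $2a\ell\kappa=O(a^{-3})$. By (3.1) we end with
$$d_{u_j}\le r_0\le\exp\big(-a+O(\sqrt a\log a)\big).$$

*Step 4: remove the loss.* Use (C1) to reduce $d_{u_j}$ to $e^{-a}$, at cost $O(2^{-j}\sqrt a\log a)$.

Both parts therefore hold with $\epsilon_j=O(a_j^{-3}+2^{-j}\sqrt{a_j}\log a_j)$. This is summable because $a_j=c2^j$. $\blacksquare$

### 3.5. The upper bound

We first reduce arbitrary microstates to a small number of families.

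**Lemma 3.4.** *Given $J$ and $\eta,\theta\in(0,1)$, there are $E$ and $\delta$ such that the following holds for all large $N$. There is a list of at most $e^{\theta N^2}$ representations of $P_J$ such that every $\pi\in\operatorname{Mic}(E,\delta,N)$ has a unitary conjugate that is $\eta$-close, on the generators of $G_J$, to a representation of $G_J$ extending a member of the list.*

*Proof.* Take $J'>J$. In $G_c$, each of the $J+2$ letters of $P_J$ commutes with a subgroup of index at most two in $D_{J'}$, and $u_J$ commutes with $D_J$.

If $E$ is large and $\delta$ is small, then $\pi|_{D_{J'}}$ is arbitrarily close to a true representation $\pi'$. (Round the almost commuting almost involutions one at a time.) Up to conjugacy there are at most $(N+1)^{2^{J'}}$ possibilities for $\pi'$.

Average the image of each letter over conjugation by its subgroup. Then replace it by a unitary polar part in the corresponding commutant. For suitable $E,\delta$ this moves it by less than $\eta/2$.

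For each letter of $P_J$, that commutant has dimension at most $4\cdot2^{-J'}N^2$. Move the letter to a point of a fixed $\eta/2$-net in the unitary group of its commutant. The resulting matrices satisfy the defining relations of $G_J$. By (C4), the number of possible restrictions to $P_J$ is at most
$$(N+1)^{2^{J'}}(2C/\eta)^{4(J+2)2^{-J'}N^2}.$$
Choose $J'$ large. $\blacksquare$

Fix $F$ and $\varepsilon$. Take any $i\ge j_0$ with $F\subset G_i$. Choose $\rho\in(0,1)$ so that two representations of $G_i$ that agree on $P_i$ and are $\rho$-close at $u_i$ are $\varepsilon/3$-close on $F$.

Let $J>i$ and $r=\rho/(R_{i+1}\cdots R_J)$. Then
$$\log(1/r)\le a_J+O(\sqrt{a_J})+\log(1/\rho).$$
By (G1) and (C4), any family splits into pieces with $d_{u_J}\le r$ at cost
$$(1+1/J)\,2^{-J}\log(2C/r)\le c+o(1)\qquad(J\to\infty).$$
Apply Proposition 3.3(a) for $j=J,\dots,i+1$. At additional cost at most $\sum_{j>i}\epsilon_j$, the pieces have $d_{u_i}\le\rho$, and hence diameter at most $\varepsilon/3$ on $F$.

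Now apply Lemma 3.4 with $\eta$ small, enlarging $E$ and decreasing $\delta$ if necessary. The representations it produces are then good, by Lemma 3.1, and $\varepsilon/3$-close on $F$ to the conjugated microstates. They form at most $e^{\theta N^2}$ families. Thus
$$\inf_{E,\delta}\limsup_N\frac{\log K_N(F,\varepsilon;E,\delta)}{N^2}\le\theta+c+o(1)+\sum_{j>i}\epsilon_j .$$
Let $\theta\to0$, then $J\to\infty$, then $i\to\infty$. This proves $h(L(G_c))\le c$.

### 3.6. The lower bound

**Lemma 3.5.** *Fix $J$, a finite set $E'\subset G_J\setminus\{1\}$ and $\delta'>0$. Put $K=2^J$. For every large $N$ there are a representation $\sigma:P_J\to U(N)$ and an integer $n=N/K-O_{J,E'}(1)$ with the following property. If $U_1,\dots,U_K\in U(n)$ are independent Haar unitaries, then*
$$u_J\mapsto U_1\oplus\dots\oplus U_K\oplus I_{N-Kn}$$
*extends $\sigma$ to a representation $\pi$ of $G_J$, and $|\operatorname{tr}\pi|<\delta'$ on $E'$ with probability at least $\frac12$.*

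*Proof.* Write each element of $E'\setminus P_J$ in reduced form $\gamma_0u_J^{e_1}\gamma_1\cdots u_J^{e_m}\gamma_m$. Here $e_k=\pm1$, $\gamma_k\in P_J$, and $\gamma_k\notin D_J$ whenever $e_k=-e_{k+1}$.

Since $P_J$ is residually finite, it has a finite quotient in which $D_J$ embeds, the elements of $E'\cap P_J$ are nontrivial, and these particular $\gamma_k$ remain outside the image of $D_J$. Let $\sigma$ be the largest multiple of the regular representation of this quotient that fits in dimension $N$, padded with a trivial summand. The padding has bounded dimension and does not affect limiting traces.

On the main summand, decompose matrices into $n\times n$ blocks according to the $K$ characters of $D_J$. Elements of $E'\cap P_J$ have trace zero there. When $e_k=-e_{k+1}$, every diagonal block of $\sigma(\gamma_k)$ has trace zero, since $\sigma(\gamma_kd)$ has trace zero for all $d\in D_J$.

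By Voiculescu's theorem [V91], the $U_i$ are asymptotically free Haar unitaries, in probability, and asymptotically free from the blocks of $\sigma$. Expand a reduced word into blocks. In every term, a block lying between $U_i^{\pm1}$ and $U_i^{\mp1}$ has trace zero. By freeness, the trace of every term tends to zero. $\blacksquare$

Fix $i\ge j_0$ and let $F=\{b_1,u_i\}$. Take $\varepsilon\in(0,1)$ with $12\sqrt\varepsilon+4\varepsilon\le e^{-a_i}$. Given $E$ and $\delta$, take any large $J>i$ with $E\subset G_J$.

Apply Lemma 3.5 with $E'$ large and $\delta'$ small. For all large $N$ we obtain a family $\Omega$ of probability at least $\frac12$. Its members, extended arbitrarily to $G_c$, lie in $\operatorname{Mic}(E,\delta,N)$. Since $b_1$ has infinite order, we may also require that $1-\operatorname{Ad}\sigma(b_1)$ has at most $\sqrt\varepsilon N^2$ singular values below $\sqrt\varepsilon$.

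Cover $\Omega$ by $K_N=K_N(F,\varepsilon;E,\delta)$ orbital balls. Consider the part of $\Omega$ in one ball, and fix $\pi_0$ in it. For every $\pi$ in this part there is a unitary $V_\pi$ with
$$\|\pi(\gamma)-V_\pi\pi_0(\gamma)V_\pi^*\|_2\le2\varepsilon\qquad(\gamma\in F).$$
Taking $\gamma=b_1$ shows that $V_\pi$ commutes with $\sigma(b_1)$ up to $2\varepsilon$. By (C3), we can split at cost
$$\omega(\varepsilon)=2\sqrt\varepsilon\log(1+2/\sqrt\varepsilon)$$
so that $V_\pi$ varies by at most $6\sqrt\varepsilon$. Each piece then has $d_{u_i}\le12\sqrt\varepsilon+4\varepsilon\le e^{-a_i}$.

Apply Proposition 3.3(b) for $j=i+1,\dots,J$. At additional cost at most $\sum_{j>i}\epsilon_j$, every piece has $d_{u_J}\le e^{-a_J}$.

On such a piece, each of the $K$ blocks $U_k$ lies in a 2-norm ball of radius $\sqrt{2K}\,e^{-a_J}$ in $U(n)$. By (C4),
$$\frac12\le K_N\cdot\exp\Big(N^2\Big(\omega(\varepsilon)+\sum_{j>i}\epsilon_j\Big)\Big)\cdot\big(C\sqrt{2K}\,e^{-a_J}\big)^{Kn^2}.$$
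Since $Kn^2/N^2\to2^{-J}$ and $a_J=c2^J$,
$$\liminf_{N\to\infty}\frac{\log K_N}{N^2}\ge c-O(J2^{-J})-\omega(\varepsilon)-\sum_{j>i}\epsilon_j .$$

The left side does not depend on $J$, so we may let $J\to\infty$. The resulting bound holds for all $E$ and $\delta$. Now let $\varepsilon\to0$ and then $i\to\infty$. The liminf version of $h(L(G_c))$ is therefore at least $c$. Together with §3.5, this proves Theorem 3. $\blacksquare$
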